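# Global convergence to the partially locked state in the mean-field Kuramoto model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benedetto, Caglioti and Montemagno proved that identical Kuramoto oscillators synchronize from every non-atomic initial distribution with order parameter $R_0>0$. We extend this to distributed frequencies, including Gaussian and Cauchy laws. If the frequencies have variance $\sigma^2$ and satisfy a mild tail condition, a coupling $K>12\sigma R_0^{-3/2}$ suffices, and the exponent $3/2$ is optimal. The best previous exponents were $3$ for the kinetic equation and $2$ for finitely many oscillators, both for bounded frequencies. If the frequency law has a density, we also obtain a coupling threshold independent of the initial datum, above which an open dense set of data converges to the partially locked state.

## 1. Setting and results

Let $f_0$ be a probability measure on $\mathbb T\times\mathbb R$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $(\theta(0),\omega)$ have law $f_0$. The mean-field Kuramoto model is
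$$\dot\theta=\omega+K\operatorname{Im}(ze^{-i\theta}),\qquad z(t)=R(t)e^{i\varphi(t)}=\mathbb E\,e^{i\theta(t)}.\tag{1}$$
The law $f_t$ of $(\theta(t),\omega)$ is the measure solution of the kinetic equation. It exists uniquely for all real $t$ and depends weakly continuously on $f_0$ [L; DF, §1]. Empirical measures give the system of $N$ oscillators.

Write $R_0=R(0)$, and let $g$ be the law of $\omega$. We call $f_0$ **diffuse** if the conditional law of $\theta(0)$ given $\omega$ has no atoms, for $g$-a.e. $\omega$. Every density is diffuse, and the flow preserves diffuseness.

For $\operatorname{Im}s>0$, let $\beta(s)$ be the root of $\beta^2-2is\beta-1=0$ in the open unit disc. It is holomorphic and extends continuously to real $s$, with
$$\beta(s)=is+\sqrt{1-s^2}\quad(|s|\le1),\qquad \beta(s)=i\big(s-\operatorname{sgn}(s)\sqrt{s^2-1}\big)\quad(|s|>1).$$
Suppose $R_*>0$ and $\Omega\in\mathbb R$ satisfy
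$$R_*=\int\beta\Big(\frac{\omega-\Omega}{KR_*}\Big)\,g(d\omega).\tag{2}$$
The corresponding **partially locked state** $f_*$ has marginal $g$ and conditional moments
$$\mathbb E[e^{ik\theta}\mid\omega]=\beta\Big(\frac{\omega-\Omega}{KR_*}\Big)^k,\qquad k\ge1.$$
Oscillators with $|\omega-\Omega|\le KR_*$ sit at $\arcsin\frac{\omega-\Omega}{KR_*}$. The others have density proportional to $|\omega-\Omega-KR_*\sin\theta|^{-1}$.

### Previous results

* **Identical oscillators.** For $g=\delta_0$, every non-stationary solution converges to a measure on two antipodal points, and to a single point if $f_0$ is non-atomic [BCM].
* **Bounded frequencies.** Morales and Poyato [MP] proved exponential convergence to the locked state if $f_0\in C^1$, $\operatorname{supp}g\subset[-W,W]$ and $K\ge CWR_0^{-3}$. They also bound the transient time.
* **Finite $N$.** Let $D=\max|\omega_i-\omega_j|$. Ha and Ryoo [HR] proved phase-locking (convergence of all phase differences) if $K>1.6DR_0^{-2}$, and for almost all initial phases if $K>1.6ND$. They conjecture a threshold independent of $N$ and of the generic initial datum.
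* **Unbounded frequencies.** Partially locked states are locally stable under regularity and spectral conditions [DFG, D]. For rational $g$, the dynamics on the Ott–Antonsen manifold reduces to an ODE [OA], and this manifold attracts analytic data [DF]. Outside that reduction, I know of no convergence theorem to partially locked states from data far from equilibrium.

### New results

Put
$$\varepsilon^2=\int\min\Big(\frac{\omega^2}{K^2},1\Big)g(d\omega),\qquad r_*=(12\varepsilon)^{2/3}.$$
For every $g$, $r_*\to0$ as $K\to\infty$. One may first shift $\omega$ by any constant. If $g$ is centred with variance $\sigma^2$, then $\varepsilon\le\sigma/K$, so
$$K>12\,\sigma R_0^{-3/2}\quad\Longrightarrow\quad R_0>r_*.$$

For identical oscillators $R$ is monotone. The following is the general substitute.

**Theorem 1 (almost monotonicity).** For every $f_0$, every $K>0$ and all $s\le t$,
$$R(t)^3\ge R(s)^3-144\,\varepsilon^2.$$
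If $R(s)>r_*$, then also $R(t)\ge\frac{12}{13}R(s)$.

The main theorems use a condition on the tail of $g$.

**(T)** $g=g_0+h\,d\omega$, where $g_0\ge0$ is any measure supported in $[-K/2,K/2]$, and $0\le h\in W^{2,1}(\mathbb R)$ satisfies $\|h\|_1+K\|h'\|_1+K^2\|h''\|_1\le\frac18$.

Condition (T) holds for all large $K$ if, outside a compact set, $g$ has a $C^2$ density with $|\omega g'|+\omega^2|g''|$ integrable. To see this, take $h=\chi(\omega/K)g$, where $0\le\chi\le1$ is smooth, vanishes on $[-\frac14,\frac14]$ and equals $1$ outside $[-\frac12,\frac12]$. This covers all compactly supported laws, Gaussian and Cauchy laws, and their finite mixtures.

**Theorem 2 (convergence).** Assume (T) and $r_*<1$. There is a partially locked state $f_*$, depending only on $g$ and $K$ and with $R_*\ge1-8\varepsilon^2$, such that every diffuse $f_0$ with $R_0>r_*$ satisfies
$$R(t)\to R_*,\qquad \varphi(t)/t\to\Omega,\qquad \operatorname{law}\big(\theta(t)-\varphi(t),\omega\big)\rightharpoonup f_*.\tag{3}$$
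If moreover $g$ is centred and supported in $[-K/2,K/2]$, and $f_0$ has an $L^2$ density, then $f_t$ converges to a fixed rotation of $f_*$ at rate $O(e^{-Kt/20})$ in the Wasserstein distance $W_2$.

**Theorem 3 (a threshold independent of the datum).** Let $g$ have a density and satisfy (T) for all large $K$. There is $K_0(g)$ such that the following holds for every $K\ge K_0(g)$. The data satisfying (3) form an open dense subset of the diffuse measures with marginal $g$, in the weak topology. They also form an open dense subset of the probability densities with marginal $g$, in $L^1$.

An exceptional set is unavoidable, since the incoherent state is stationary. The next theorem allows atoms. For $g=\delta_0$ it is the main theorem of [BCM].

**Theorem 4 (arbitrary measures, finite $N$).** Let $g$ be centred and supported in $[-W,W]$. Let $f_0$ be any datum with $R_0>r_*$ and $KR_0\ge2W$. Then $R\to R_\infty>0$ and $\varphi\to\varphi_\infty$. Almost surely $\theta(t)$ converges, and modulo $2\pi$ its limit is
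$$\varphi_\infty+\arcsin\frac{\omega}{KR_\infty}\qquad\text{or}\qquad\varphi_\infty+\pi-\arcsin\frac{\omega}{KR_\infty}.$$
Outside a null set, the second case occurs for at most one initial phase for each $\omega$.

In particular, $N$ oscillators phase-lock if $K>6DR_0^{-3/2}$. They phase-lock for almost all initial phases if $K>6N^{3/4}D$.

**Theorem 5 (the exponent $3/2$ is optimal).**

(a) Let $g$ be an even density with variance $\sigma^2<\infty$. There is $c>0$ such that, for all large $K$, some datum of the form $g(\omega)\times(\text{smooth function})$, with marginal $g$, has $R_0\ge c(\sigma/K)^{2/3}$ and $\sup_{t\ge0}R(t)\le r_*$.

(b) There is $c>0$ such that, for all small $D/K>0$, some system of four oscillators has a solution with $R_0\ge c(D/K)^{2/3}$ that does not phase-lock.

Thus no condition $K\ge C\sigma R_0^{-a}$ or $K\ge CDR_0^{-a}$ with $a<3/2$ can suffice.

The constants are not optimized, and the bound $1.6DR_0^{-2}$ of [HR] remains smaller than ours when $R_0$ exceeds about $0.07$. We do not bound the transient time. Theorem 3 is a mean-field counterpart of the Ha–Ryoo conjecture, which we do not settle for finite $N$.

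From now on we rescale time and frequencies so that $K=1$.

## 2. Almost monotonicity

A **frame** is a solution $\psi$ of $\dot\psi=\operatorname{Im}(ze^{-i\psi})$, that is, a test oscillator of frequency zero. Put
$$x=\theta-\psi,\qquad Z=Z_1+iZ_2=ze^{-i\psi}=\mathbb Ee^{ix}.$$
Then $\dot\psi=Z_2$ and
$$\dot x=\omega-Z_1\sin x-Z_2(1-\cos x).\tag{4}$$
Let $J$ be the arc $[-\pi/2,\pi/2]\subset\mathbb T$.

**Lemma 6.** Suppose $Z_1-|Z_2|\ge\lambda>0$ on a time interval starting at $t_0$, and let $x$ solve (4).

(a) On that interval,
$$\cos x(t)\ge\cos x(t_0)-\mathbf 1_{|\omega|<\lambda}\sin^2x(t_0)-2\min(\omega^2/\lambda^2,1).$$

(b) If the interval is $[t_0,\infty)$ and $|\omega|<\lambda$, then $|x(t)-x(t_0)|\le2\pi$. For all $x(t_0)\in\mathbb T$ but at most one, $x$ enters $J$, stays there, and satisfies $\liminf\cos x\ge1-\omega^2/\lambda^2$.

*Proof.* Part (a) is trivial if $|\omega|\ge\lambda$, so let $|\omega|<\lambda$. On $J$ we have $1-\cos x\le|\sin x|$, hence
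$$\tfrac{d}{dt}|x|\le|\omega|-\lambda\sin|x|.\tag{5}$$
If $x(t_0)\in J$, then $|x(t)|\le\max\{|x(t_0)|,\arcsin(|\omega|/\lambda)\}$. So $\cos x(t)\ge\cos x(t_0)-\omega^2/\lambda^2$. If $x(t_0)\notin J$, then $\cos x(t_0)-\sin^2x(t_0)\le-1$. This proves (a).

By (5), $x$ cannot cross $\pi/2+2\pi\mathbb Z$ upwards or $-\pi/2+2\pi\mathbb Z$ downwards. This gives the bound $2\pi$ and the invariance of $J$. Inequality (5) also gives the lower limit for solutions that enter $J$.

Outside $J$, the variable $p=\cot(x/2)\in(-1,1)$ satisfies $\dot p=Z_1p+Z_2-\frac\omega2(1+p^2)$. Two solutions outside $J$ therefore obey
$$\tfrac d{dt}|p-\tilde p|\ge(Z_1-|\omega|)\,|p-\tilde p|.\tag{6}$$
So at most one stays outside $J$ forever. ∎

The last step is the repulsion argument of [BCM]. In the next lemma, as in [HR], we wait until the order parameter stalls and then follow a cluster. The gain comes from doing so near the maximum of $R$, where a lower bound on $Z_1$ also controls $Z_2$.

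**Lemma 7.** Let $I=[0,t_1]$ or $[0,\infty)$, and suppose $\rho:=\sup_IR>r_*$. For every sufficiently small $\eta>0$ there are $t_0\in I$ and a frame such that, for all $t\ge t_0$ in $I$,
$$Z_1(t)\ge\rho-\frac{11\varepsilon^2}{\rho^2}-\frac{4\eta}\rho>\frac{12}{13}\rho,\qquad |Z_2(t)|\le\frac5{13}\rho.\tag{7}$$

*Proof.* We have $\varepsilon^2<\rho^3/144$ and $\frac{11}{144}<\frac1{13}$. So the strict inequality in (7) holds for small $\eta$.

Let $A=\{|\omega|\le1\}$, $m=\mathbb P(A^c)$ and $a(t)=\mathbb E[\mathbf 1_Ae^{i\theta}]$. Then $a$ is $C^1$, and
$$|z-a|\le m\le\varepsilon^2\le\min(\varepsilon/12,\ \rho/144).$$
Start at a time when $|a|\ge\rho-m-\eta$, and move forward as long as $\frac d{dt}|a|>\eta$. Since $|a|\le1$, we reach a time $t_0$ with
$$|a(t_0)|\ge\rho-m-\eta\ge0.9\rho,$$
at which either $t_0=t_1$ or $\frac d{dt}|a|\le\eta$. Choose the frame with $\psi(t_0)=\arg a(t_0)$. Then $Z_1(t_0)\ge\rho-2m-\eta$. Since $|Z|\le\rho$, this settles the case $t_0=t_1$.

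Otherwise put $S=\mathbb E[\mathbf 1_A\sin^2x(t_0)]$. At time $t_0$, Cauchy–Schwarz gives
$$\eta\ge\tfrac d{dt}|a|=-\mathbb E[\mathbf 1_A\dot\theta\sin x]\ge|a|S-(\varepsilon+m)\sqrt S\ge\frac{|a|S}2-\frac{(\varepsilon+m)^2}{2|a|}.$$
Hence $S\le2\varepsilon^2/\rho^2+3\eta/\rho$.

As long as $Z_1\ge\frac{12}{13}\rho$, the bound $|Z|\le\rho$ gives $|Z_2|\le\frac5{13}\rho$. Lemma 6(a) then applies with $\lambda=\frac7{13}\rho$. We have
$$2\,\mathbb E\min(\omega^2/\lambda^2,1)\le2\varepsilon^2/\lambda^2\le7\varepsilon^2/\rho^2.\tag{8}$$
Taking expectations in Lemma 6(a),
$$Z_1(t)\ge\rho-2m-\eta-S-\frac{7\varepsilon^2}{\rho^2}\ge\rho-\frac{11\varepsilon^2}{\rho^2}-\frac{4\eta}\rho.$$
The right side exceeds $\frac{12}{13}\rho$. By continuity, (7) holds for all $t\ge t_0$ in $I$. ∎

**Proof of Theorem 1.** There is nothing to prove if $R(s)\le r_*$. Otherwise apply Lemma 7 on $[s,t]$, where $\rho\ge R(s)$, and let $\eta\to0$. This gives $R(t)\ge\rho-11\varepsilon^2/\rho^2\ge\frac{12}{13}\rho$. Cubing the first inequality gives $R(t)^3\ge\rho^3-33\varepsilon^2$. ∎

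## 3. Proof of Theorem 4

Take $\theta(0)\in[0,2\pi)$ and apply Lemma 7 on $[0,\infty)$. Since $W\le\rho/2<\frac7{13}\rho$, Lemma 6(b) shows that $x$ is uniformly bounded. So is $u=\theta-\varphi=x-\arg Z$.

Since $\mathbb E\omega=0$, the functional of van Hemmen and Wreszinski [vHW],
$$\mathbb E[\omega\theta]+R^2/2=\mathbb E[\omega u]+R^2/2,$$
is bounded. Its derivative is $\mathbb E\dot\theta^2$. Thus $\int_0^\infty\dot\theta^2dt<\infty$ almost surely. As $\ddot\theta$ is bounded,
$$\dot\theta=\omega-R\sin u\to0\quad\text{almost surely}.$$

For $t\ge t_0$ we have $|\omega|/R\le\frac{13}{24}$. So $\cos u$ eventually has a constant random sign $s$, and $\cos u-s\sqrt{1-\omega^2/R^2}\to0$. Since $R=\mathbb E\cos u$, we get $F(R(t))\to0$, where
$$F(r)=r-\mathbb E\big[s\sqrt{1-\omega^2/r^2}\,\big].$$
This function is analytic on $(W,\infty)$ and tends to infinity, so its zeros are isolated. The limit set of $R$ is connected and lies in $(W,\infty)$. Hence $R$ converges.

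It follows that $u$ converges almost surely, and boundedly. Since $\mathbb E\theta$ is constant, $\varphi=\mathbb E\theta-\mathbb Eu$ converges. This gives the two stated limits.

Next, $|\dot z|\le\mathbb E|\dot\theta|\to0$, so $\dot\varphi\to0$. The angle $\chi=\arg Z$ satisfies $|\chi|\le\arcsin\frac5{13}$ and $\dot\chi=\dot\varphi-R\sin\chi$. Hence $\chi\to0$. Lemma 6(b) now gives $s=1$ except for at most one initial phase for each $\omega$.

For $N$ oscillators, centre the frequencies. Then $\sigma\le D/2$ and $W\le D$, so $R_0>r:=(6D)^{2/3}$ implies both hypotheses.

For the last assertion we use the volume argument of [HR]. Every datum that does not phase-lock lies in the compact forward-invariant set
$$E=\{R(t)\le r\text{ for all }t\ge0\}\subset\mathbb T^N.$$
The vector field has divergence $1-NR^2$. If $6N^{3/4}D<1$, this is at least $1-Nr^2>0$ on $E$. The flow maps $E$ into itself and expands its volume exponentially, so $E$ is null. ∎

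## 4. Complex frequencies

In any frame, $w=e^{ix}$ satisfies
$$\dot w=i(\omega-Z_2)w+\tfrac12(Z-\bar Zw^2).\tag{9}$$
Following Ott and Antonsen [OA], we regard $Z(t)$ as given and allow $\omega=\xi+i\eta$ with $\eta\ge0$. The quantity $q=1-|w|^2$ satisfies
$$\dot q=2\eta|w|^2-q\operatorname{Re}(\bar Zw).\tag{10}$$
So the closed and the open unit disc are forward invariant.

Let $\Phi_t^\omega$ be the flow of (9) from time $0$. It is holomorphic in $\omega$ and in the initial point, and continuous up to the boundary. For real $\omega$ it is a Möbius automorphism of the disc, because (9) is a Riccati equation preserving the circle (cf. [MMS]).

**Lemma 8.** Let $\eta>0$. Let $w,\tilde w$ solve (9) in the open disc, with the same $\omega$ and with bounded continuous fields $Z,\tilde Z$. Then
$$\limsup_{t\to\infty}|w-\tilde w|\le\frac2\eta\limsup_{t\to\infty}|Z-\tilde Z|.$$

*Proof.* Put $v=w-\tilde w$ and $V=Z-\tilde Z$. Then
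$$\dot v=\Big[i(\omega-Z_2)-\tfrac12\big(\bar Zw+\overline{\tilde Z}\tilde w\big)\Big]v-i(\operatorname{Im}V)\tilde w+\tfrac12(V-\bar Vw\tilde w).$$
The terms containing $V$ have total modulus at most $2|V|$. Set $Q=\sqrt{q\tilde q}\le1$ and $Y=|v|/Q$. By (10),
$$\dot Y\le-\eta\Big(\frac1q+\frac1{\tilde q}-1\Big)Y+\frac{2|V|}Q\le\frac{-\eta Y+2|V|}{Q},$$
because $1/q+1/\tilde q-1\ge2/Q-1\ge1/Q$. Since $1/Q\ge1$, it follows that $\limsup Y\le\frac2\eta\limsup|V|$. Finally, $|v|\le Y$. ∎

Let $\mathcal A$ be the class of bounded holomorphic functions on the upper half-plane that are continuous up to $\mathbb R$. For $F\in\mathcal A$ and $b\in W^{2,1}(\mathbb R)$,
$$\int bF\,d\xi=\int(b+ib')(\xi)F(\xi+i)\,d\xi-\int_0^1\!\!\int\eta\,b''(\xi)F(\xi+i\eta)\,d\xi\,d\eta.\tag{11}$$
This is a form of the standard almost-analytic extension formula. To prove it, put $I(\eta)=\int b(\xi)F(\xi+i\eta)d\xi$. Then $I'=-i\int b'F$ and $I''=-\int b''F$, and (11) is Taylor's formula $I(0)=I(1)-I'(1)+\int_0^1\eta I''d\eta$.

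By (11) and the density of $W^{2,1}$ in $L^1$, we obtain the following fact.

**(W)** If $F_t\in\mathcal A$ are uniformly bounded and tend to $0$ pointwise in the open half-plane, then $\int bF_t\,d\xi\to0$ for every $b\in L^1(\mathbb R)$.

The next lemma gives weak attraction to the Ott–Antonsen manifold, without the analyticity assumed in [OA, DF].

**Lemma 9.** Let $b\in L^1(\mathbb R)$. Let $\mu_\omega$ be a measurable family of probability measures on the unit circle, non-atomic for a.e. $\omega$ with $b(\omega)\ne0$. For every $k\ge1$,
$$\int b(\omega)\Big[\int\Phi_t^\omega(w)^k\mu_\omega(dw)-\Phi^\omega_t(0)^k\Big]d\omega\to0\qquad(t\to\infty).$$

*Proof.* Write $\Phi_t^\omega(w)^k=\sum_{n\ge0}c_n(t,\omega)w^n$. Then $c_n(t,\cdot)\in\mathcal A$ and $|c_n|\le1$.

For $\operatorname{Im}\omega>0$ and $|w|<1$, Lemma 8 with $\tilde Z=Z$ gives $\Phi^\omega_t(w)-\Phi^\omega_t(0)\to0$. By Cauchy's formula, $c_n(t,\omega)\to0$ for $n\ge1$. Apply (W) to each $c_n$, with weight $b(\omega)\int w^nd\mu_\omega$, and sum over $n$. This proves the claim with $\Phi_t^\omega(rw)$ in place of $\Phi_t^\omega(w)$, for every fixed $r<1$.

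It remains to let $r\uparrow1$ uniformly in $t$. Write a disc automorphism as $\Phi(w)=e^{i\gamma}\frac{w-\tau\zeta}{1-\tau\bar\zeta w}$, with $|\zeta|=1$ and $0\le\tau<1$. For $|w|=1$ and $0\le s\le1$ we have $|1-s\bar\zeta w|\ge\frac12|w-\zeta|$. Hence
$$|\Phi(w)-\Phi(rw)|=\frac{(1-\tau^2)(1-r)}{|1-\tau\bar\zeta w|\,|1-r\tau\bar\zeta w|}\le\frac{4(1-r)}{|w-\zeta|^2}.$$
A non-atomic measure gives uniformly small mass to short arcs. So
$$\sup_\Phi\int|\Phi(w)^k-\Phi(rw)^k|\,\mu_\omega(dw)\to0\qquad(r\uparrow1).$$
Dominated convergence in $\omega$ completes the proof. ∎

## 5. Proof of Theorem 2

Here $\varepsilon<\frac1{12}$. Let
$$\Gamma=\{Z\in\mathbb C:\ |Z|\le1,\ Z_1\ge\tfrac{12}{13}\}.$$
On $\Gamma$ we have $|Z_2|\le\frac5{13}$.

**Step 1: the field enters $\Gamma$.** Take the frame of Lemma 7 on $[0,\infty)$. Since $f_{t_0}$ is diffuse, the exceptional phases in Lemma 6(b) have probability zero. Fatou's lemma and (8) give
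$$\liminf Z_1\ge1-7\varepsilon^2/\rho^2>1-\tfrac7{144}>\tfrac{12}{13}.$$
Shift the time origin so that $Z(t)\in\Gamma$ for all $t\ge0$. Let $\mu_\omega$ be the conditional law of $w(0)$ given $\omega$.

**Step 2: the stationary state.** Let $|\omega|\le\frac12$ and $Z\in\Gamma$. On $J$, the variable $y=\tan(x/2)$ satisfies
$$\dot y=\tfrac\omega2(1+y^2)-Z_1y-Z_2y^2.\tag{12}$$
Thus $\frac d{dt}|y|\le P(|y|)$, where
$$P(y)=\tfrac{|\omega|}2(1+y^2)-\tfrac{12}{13}y+\tfrac5{13}y^2.$$
The function $P$ is convex, both $P(\frac12)$ and $P(1)$ are at most $-\frac1{26}$, and $P(|\omega|)\le0$. This has two consequences.

* At most $13$ time units after entering $J$, a solution has $|y|\le\frac12$, and this bound persists.
* For constant $Z\in\Gamma$, equation (12) has an equilibrium $y_Z$ with $|y_Z|\le|\omega|$. It is attracting, since $\omega y_Z-Z_1-2Z_2y_Z<0$.

For constant $Z\in\Gamma$ and any $\omega$ in the closed upper half-plane, (9) has the equilibrium
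$$\alpha_Z(\omega)=\frac Z{|Z|}\,\beta\Big(\frac{\omega-Z_2}{|Z|}\Big).$$
For real $|\omega|\le\frac12$ this is the unique attracting equilibrium on the circle. It therefore corresponds to $y_Z$, and $\operatorname{Re}\alpha_Z\ge1-2\omega^2$. Consequently $\operatorname{Re}\alpha_Z(\omega)\ge1-8\min(\omega^2,1)$ for all real $\omega$, and
$$\operatorname{Re}\int\alpha_Z\,dg\ge1-8\varepsilon^2>\tfrac{12}{13}.$$

So the continuous map $Z\mapsto\int\alpha_Z\,dg$ sends the compact convex set $\Gamma$ into itself. By Brouwer's theorem it has a fixed point $Z^*$, which we choose independently of $f_0$. Then $R_*=|Z^*|$ and $\Omega=Z_2^*$ solve (2). Put
$$\alpha=\alpha_{Z^*},\qquad y_*=y_{Z^*},\qquad\Delta=\limsup_{t\to\infty}|Z(t)-Z^*|.$$

**Step 3: the central frequencies.** For $|\omega|\le\frac12$,
$$\tfrac d{dt}(y-y_*)=-\big[Z_1+(Z_2-\tfrac\omega2)(y+y_*)\big](y-y_*)-(Z_1-Z_1^*)y_*-(Z_2-Z_2^*)y_*^2.$$
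Once $|y|\le\frac12$, the bracket is at least $\kappa:=\frac{12}{13}-\frac5{13}-\frac14=\frac{15}{52}$. From then on,
$$\tfrac d{dt}|y-y_*|\le-\kappa|y-y_*|+\tfrac{\sqrt5}2|\omega|\,|Z-Z^*|.\tag{13}$$
Also $|w-\alpha|\le2|y-y_*|$ and $\sqrt5/\kappa<8$. By Lemma 6(b) and diffuseness, almost every oscillator with $|\omega|\le\frac12$ therefore satisfies
$$\limsup|w(t)-\alpha(\omega)|\le8|\omega|\Delta.\tag{14}$$

**Step 4: the tail.** Let $F_t(\omega)=\Phi_t^\omega(0)-\alpha(\omega)$. Then $F_t\in\mathcal A$ and $|F_t|\le2$. Lemma 8 with $\tilde Z\equiv Z^*$ gives
$$\limsup|F_t(\xi+i\eta)|\le2\Delta/\eta.\tag{15}$$
The factor $\eta$ in (11) cancels this singularity. By Fatou's lemma and (T),
$$\limsup\Big|\int hF_t\,d\xi\Big|\le2\Delta\big(\|h\|_1+\|h'\|_1+\|h''\|_1\big)\le\frac\Delta4.\tag{16}$$

**Step 5: conclusion.** We have
$$Z(t)-Z^*=\int\Big[\int\Phi^\omega_t(w)\,\mu_\omega(dw)-\alpha(\omega)\Big]\big(g_0(d\omega)+h\,d\omega\big).$$
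For the $g_0$ part use (14) and $\int|\omega|\,dg_0\le\varepsilon$. For the $h$ part use Lemma 9 and (16). This gives
$$\Delta\le\big(8\varepsilon+\tfrac14\big)\Delta\le\tfrac{11}{12}\Delta.$$
Hence $\Delta=0$ and $R\to R_*$. Since $\dot\psi=Z_2\to\Omega$ and $\varphi-\psi=\arg Z$ converges, $\varphi/t\to\Omega$.

Now let $k\ge1$ and let $b$ be bounded and measurable. Use (14) on the $g_0$ part. On the $h$ part use Lemma 9, and apply (W) to $\Phi_t^\omega(0)^k-\alpha(\omega)^k$, which tends to $0$ in the open half-plane by (15). We obtain
$$\mathbb E[b(\omega)w(t)^k]\to\int b\,\alpha^k\,dg.$$
Since $e^{i(\theta-\varphi)}=w\bar Z/|Z|$, this proves (3).

**Step 6: the exponential rate.** Make the additional assumptions of the theorem. All oscillators of $f_*$ are then locked, so the imaginary part of (2) gives $\Omega=0$. The density is still in $L^2$ after the time shift of Step 1.

Let $\tau$ be the time at which $x$ enters $J$. In (6) we have $Z_1-|\omega|>\frac25$. So for each $\omega$, the initial phases with $\tau>t$ have Lebesgue measure at most $4e^{-2t/5}$. By Cauchy–Schwarz, $\mathbb P(\tau>t)\le Ce^{-t/5}$, and hence $\mathbb Ee^{\tau/10}<\infty$.

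Integrating (13) from time $\tau+13$ gives
$$|w(t)-\alpha|\le2e^{-(t-\tau-13)/10}+\sqrt5\,|\omega|\int_0^te^{-\kappa(t-s)}|Z(s)-Z^*|\,ds.$$
This bound is trivial for earlier $t$. The function $M=\mathbb E|w-\alpha|\ge|Z-Z^*|$ therefore satisfies
$$M(t)\le Ce^{-t/10}+\tfrac{\sqrt5}{12}\int_0^te^{-\kappa(t-s)}M(s)\,ds.$$
Since $\frac{\sqrt5}{12}<\kappa-\frac1{10}$, we get $M=O(e^{-t/10})$. Then $\dot\psi=Z_2=O(e^{-t/10})$, so $\psi$ converges at the same rate. The $W_2$ bound follows from $\mathbb E|w-\alpha|^2\le2M$. ∎

## 6. Proof of Theorem 3

We first show that a solution with small $R$ eventually stays away from antipodal two-cluster configurations. We then show that this makes it unstable.

**Lemma 10.** For each probability density $g$ there is $c\in(0,\frac13)$ such that every $F\in\mathcal A$ with $|F|\le1$ and $|\int Fg|\le\frac12$ satisfies $|\int F^2g|\le1-3c$. The same $c$ works for all dilates of $g$.

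*Proof.* Suppose not. After multiplying by unimodular constants, we get $F_n$ with $|\int F_ng|\le\frac12$ and $\int F_n^2g\to1$. Then $F_n^2\to1$ in $g$-measure.

Fix $0<\delta\le\frac14$, and let $E_n^\pm=\{\xi:|F_n(\xi)\mp1|<\delta\}$. Then
$$g(E_n^+)+g(E_n^-)\to1,\qquad|g(E_n^+)-g(E_n^-)|\le\tfrac12+\delta+o(1).$$
So both sets have $g$-measure at least $\frac19$ for large $n$.

The law $g$ is absolutely continuous with respect to the harmonic measure $d\xi/(\pi(1+\xi^2))$. Hence both sets have harmonic measure at least some $\gamma>0$ that depends only on $g$. Subharmonicity of $\log|F_n\mp1|$ gives $|F_n(i)\mp1|\le2\delta^\gamma$ for both signs. Thus $2\le4\delta^\gamma$, which is false for small $\delta$.

The last assertion holds because $\mathcal A$ is invariant under dilations. ∎

In particular, the normalization $K=1$ does not change $c$. Choose $K_0$ so that (T) and $r_*\le c^2/12$ hold for all $K\ge K_0$. Then $\varepsilon\le r_*/12$ and $r_*<R_*$.

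By Theorem 2, a diffuse datum satisfies (3) if and only if $R(t)>r_*$ for some $t\ge0$. This condition is weakly open, hence also open in $L^1$.

To prove density, take a diffuse solution with $R(t)\le r_*$ for all $t\ge0$. In any frame, apply Lemma 9 with $b=g$ and $k=1,2$, and Lemma 10 with $F(\omega)=\Phi_t^\omega(0)$. We find $T\ge0$ such that
$$|\mathbb Ee^{2i\theta(t)}|\le1-2c\qquad(t\ge T).\tag{17}$$

**A cone estimate.** Let $\tilde\theta$ be another solution of (1), on the same probability space and with the same $\omega$. Suppose that $\tilde R(t)\le r_*$ for all $t\ge T$. In this section write $w=e^{i\theta}$, $\tilde w=e^{i\tilde\theta}$, and
$$v=\tilde w-w,\qquad V=\mathbb Ev,\qquad\zeta=\mathbb E[\mathbf 1_Av],\qquad d=(\mathbb E|v|^2)^{1/2},$$
where $A=\{|\omega|\le1\}$. We claim that
$$|\zeta(T)|\le\tfrac c2\,d(T).\tag{18}$$

We have $|V|\le d$ and $|V-\zeta|\le\varepsilon d$. Also
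$$\dot v=i\omega v+\tfrac12(V-\bar Vw^2)-\tfrac12\overline{\tilde z}\,(\tilde w+w)v.$$
The first term does not change $|v|$, so $\frac d{dt}|v|\le|V|+r_*|v|$. Hence, for a.e. $t\ge T$,
$$\dot d\le|\zeta|+2r_*d.$$

Next multiply the equation for $v$ by $\mathbf 1_A$ and take expectations. Using $\mathbb E[\mathbf 1_A|\omega v|]\le\varepsilon d$ and $\mathbb P(A^c)\le\varepsilon$, we get
$$\big|\dot\zeta-\tfrac12(\zeta-\bar\zeta\,\mathbb Ew^2)\big|\le(3\varepsilon+r_*)d\le2r_*d.$$
By (17), $\frac d{dt}|\zeta|\ge c|\zeta|-2r_*d$.

Therefore the bounded Lipschitz function $H=|\zeta|-\frac c2d$ satisfies
$$\dot H\ge\tfrac c2|\zeta|-3r_*d\ge\tfrac c2H$$
almost everywhere on $[T,\infty)$. This forces $H(T)\le0$, which is (18).

**A perturbation violating (18).** Define $\tilde\theta$ by
$$\tilde\theta(T)=\theta(T)-\tau\sin\theta(T),$$
with $\tau>0$ small. By (17), $S:=\mathbb E\sin^2\theta(T)\ge c$. At time $T$ we have $d\le\tau\sqrt S$ and $\operatorname{Re}V=\tau S+O(\tau^2)$. So
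$$H(T)\ge\tau\sqrt S\big(\sqrt c-\varepsilon-\tfrac c2\big)-O(\tau^2)>0$$
for all small $\tau>0$. Hence $\tilde R$ exceeds $r_*$ at some time after $T$.

Solve (1) backwards from time $T$ to obtain $\tilde f_0$. By Gronwall's inequality, $\tilde z\to z$ uniformly on $[0,T]$ as $\tau\to0$. We have $\tilde\theta(0)=G^\omega_\tau(\theta(0))$, where $G_\tau^\omega$ is the original flow up to time $T$, followed by $\theta\mapsto\theta-\tau\sin\theta$, followed by the inverse of the perturbed flow.

For each $\omega$, the map $G_\tau^\omega$ is a circle diffeomorphism that tends to the identity in $C^1$. Thus $\tilde f_0$ is diffuse, has marginal $g$, and tends weakly to $f_0$. If $f_0$ is a density, so is $\tilde f_0$, and the convergence holds in $L^1$ by dominated convergence in $\omega$. Each $\tilde f_0$ satisfies (3), so density is proved. ∎

## 7. Proof of Theorem 5

### Part (a)

After normalizing $K=1$, write $\omega=\delta^3\xi$. Here $\xi$ has a fixed even law with $\mathbb E\xi^2=1$, and $\delta^3$ is the original ratio $\sigma/K$. Then $r_*<6\delta^2$.

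We use data invariant under $(\theta,\omega)\mapsto(-\theta,-\omega)$, for which $z(t)$ is real. We first construct one for which $z$ starts positive, of order $\delta^2$, and later falls below $-r_*$.

Let $n(\xi)=\frac12(\mathbb Ee^{-\xi^2}-e^{-\xi^2})$. It has mean zero and is strictly increasing in $\xi^2$, so $B:=\mathbb E[n(\xi)\xi^2]>0$. Fix $T$ with $BT^2\ge32$. Then fix $\mu\in(0,1)$ with $e^{4\mu T}-1\le B/2$.

Let $s$ be a random sign with $\mathbb E[s\mid\xi]=n(\xi)+\mu\delta^2$. Put $\theta(0)=0$ if $s=1$, and $\theta(0)=\pi$ if $s=-1$. In the variables $\theta=\theta(0)+\delta x$, $z=\delta^2r$ and $\tau=\delta^2t$, the system is
$$\frac{dx}{d\tau}=\xi-sr\frac{\sin\delta x}\delta,\qquad x(0)=0,\qquad r=\mu-\mathbb E\Big[s\,\frac{1-\cos\delta x}{\delta^2}\Big].$$

Consider the maximal interval $[0,\tau_1]\subset[0,T]$ on which $-6\le r\le2\mu$. There $x$ has the sign of $\xi$, and $|x|\le|\xi|Te^{6T}$. If $\delta|\xi|Te^{6T}\le\pi$, then $0\le\sin(\delta|x|)/\delta\le|x|$, so
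$$|x|\ge|\xi|\tau e^{-2\mu T}\quad(s=1),\qquad|x|\le|\xi|\tau e^{2\mu T}\quad(s=-1).$$
In both cases $sx^2\ge(s-B/2)\xi^2\tau^2$. By dominated convergence, uniformly on $[0,\tau_1]$ as $\delta\to0$,
$$r(\tau)\le\mu-B\tau^2/4+o(1).$$
For small $\delta$, therefore, $r$ cannot reach $2\mu$, and it must reach $-6$ before time $T$. At that moment $z<-r_*$.

Convolve this datum in $\theta$ with a sufficiently narrow Poisson kernel. By continuous dependence, we obtain a symmetric datum $f^0$ of the required form, with $z(0)\ge\mu\delta^2/2$ and with $z<-r_*$ at some later time.

Let $f^1=g(\omega)(1+\cos\theta)/(2\pi)$, for which $z(0)=\frac12>r_*$. Put $f^\lambda=(1-\lambda)f^0+\lambda f^1$, and let $z^\lambda$ be its order parameter. The sets
$$U_\pm=\{\lambda\in[0,1]:\ \pm z^\lambda(t)>r_*\text{ for some }t\ge0\}$$
are open and nonempty. They are disjoint, because by Theorem 1 $z$ never vanishes after $|z|$ has exceeded $r_*$. So some $\lambda$ lies in neither set. That datum has $R_0\ge\mu\delta^2/2$ and $\sup_{t\ge0}R\le r_*$. ∎

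### Part (b)

Let $\nu=\gamma\delta^3$, where $\gamma$ is a small absolute constant and $\delta$ is small. Take phases $\pm(p-q)$ and $\pm(\pi+p+q)$, with respective frequencies $\pm(\delta^3+\nu)$ and $\pm(\delta^3-\nu)$. Then $D=2(1+\gamma)\delta^3$ and $z=\sin p\sin q$. With $u=\tan q$, the equations become
$$\dot p=\delta^3+\sin p\cos p\sin^2q,\qquad\dot u=u\sin^2p-\nu(1+u^2).$$

Solve them backwards from $p(0)=u(0)=0$. For $t\le0$,
$$u(t)=\nu\int_t^0\big(1+u(t')^2\big)\exp\Big(-\int_t^{t'}\sin^2p\Big)dt'\ \ge0.$$
We claim that for all $t\le0$,
$$0\le u\le1,\qquad\delta^3/2\le\dot p\le2\delta^3.\tag{19}$$

For $v\ge0$ and an absolute constant $c_1>0$,
$$\int_p^{p+v}\sin^2=\frac{v-\sin v}2+\sin v\,\sin^2\Big(p+\frac v2\Big)\ge c_1\big(v\sin^2p+\min(v^3,v)\big).$$
So, as long as (19) holds on $[t,0]$,
$$u(t)\le\frac{4\nu}{\delta^3}\int_0^\infty\exp\Big(-\frac{c_1\big(v\sin^2p(t)+\min(v^3,v)\big)}{2\delta^3}\Big)dv\le C\nu\min\Big(\frac1{\sin^2p(t)},\frac1{\delta^2}\Big),$$
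with $C$ absolute. Hence $u\le C\gamma\delta$ and
$$|\dot p-\delta^3|\le|\sin p|\,u^2\le C^2\gamma^2\delta^3.$$
For small $\gamma$ these estimates strictly improve the upper bound on $u$ and both bounds on $\dot p$. The claim follows by continuity.

The $\alpha$-limit set of this orbit on the torus contains a solution satisfying (19) for all real $t$. It does not phase-lock, because $2(p-q)\to\infty$.

Choose the time origin of that solution so that $p(0)\equiv\delta\pmod{2\pi}$. Then $\sin^2p\le9\delta^2$ on $[0,\delta^{-2}]$. Since $u(\delta^{-2})\ge0$, variation of constants gives
$$u(0)\ge e^{-9}\nu\delta^{-2}=e^{-9}\gamma\delta.$$
Therefore $R_0=\sin\delta\,\sin q(0)\ge c\,\delta^2$ for an absolute constant $c>0$, which is the required bound. ∎
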